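\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NT}{\widetilde{N}}
\newcommand{\av}[1]{\langle #1\rangle_{\rm per}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The parabolic Neumann problem with $H^{\frac12}$-regularity in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
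We study the Neumann problem
\[
\left\{
\begin{array}{rcll}
\partial_t u-\dv(A(x,t)\nabla u)&=&0 &\text{in } \R^{n+1}_+\times\R,\\
\partial_{\nu_A}u&=&g &\text{on } \R^n\times\R,
\end{array}
\right.
\]
for Hermitian coefficients which are independent of the transversal variable and merely measurable in $x$. Solvability for $g\in L^2$ is known when $A$ does not depend on time. We prove that it persists when $A$ is piecewise $H^{\frac12}$ in $t$. The exponent is optimal: for $n\ge2$ there is a real symmetric matrix, of class $H^\alpha$ in time for every $\alpha<\frac12$, for which the problem is solvable in no $L^p$. The construction also gives a real non-symmetric, transversally independent matrix for which the elliptic Neumann problem is solvable in no $L^p$.
\vspace{.5cm}

\noindent\textbf{keywords:} Neumann problem, non-autonomous parabolic equations, Rellich estimate, Sobolev regularity
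\end{abstract}

\section{Introduction}\label{s1}

Let $n\ge1$ and $\Omega=\{X=(x,\lambda): x\in\R^n,\ \lambda>0\}$. Put $\Hi=L^2(\Omega)$ and $\V=H^1(\Omega)$, and let $\V'$ be the anti-dual of $\V$. We write $\nabla=(\nabla_x,\partial_\lambda)$, and $\Tr$ for the trace on $\{\lambda=0\}$. A measurable function $A$ on $\Omega\times\R$, with values in the complex $(n+1)\times(n+1)$ matrices, defines the forms
\[
\fra(t,u,v)=\int_\Omega A(X,t)\nabla u\cdot\overline{\nabla v}\,dX,\qquad u,v\in\V .
\]
The following conditions will be used.
\begin{itemize}
\item{} [H1]: $A=A(x,t)$ does not depend on $\lambda$ (transversal independence),
\item{} [H2]: $|A|\le M$ and $\re A\xi\cdot\overline\xi\ge\kappa|\xi|^2$ for some $\kappa,M>0$ (ellipticity),
\item{} [H3]: $A=A^*$ (symmetry).
\end{itemize}
The Neumann problem for $\partial_t-\dv A\nabla$ with datum $g$ is
\begin{equation}\label{P}\tag{P}
\langle u'(t),v\rangle+\fra(t,u(t),v)=\int_{\R^n}g(x,t)\,\overline{\Tr v}\,dx,\qquad v\in\V .
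\end{equation}
Call $g\in L^2(\R^n\times\R)$ \emph{admissible} if it vanishes outside a bounded time interval. For such $g$, Lions' theorem \cite{Li} provides exactly one solution $u\in L^2_{\rm loc}(\R;\V)\cap H^1_{\rm loc}(\R;\V')$ which vanishes for $t$ near $-\infty$. This is what we mean by the solution of (P).

The behaviour of $\nabla u$ at the boundary is measured by the non-tangential maximal function
\[
\NT F(x,t)=\sup_{\delta>0}\Big(\frac1{|W_\delta|}\int_{W_\delta(x,t)}|F|^2\Big)^{\frac12},
\]
where $W_\delta(x,t)=B(x,\delta)\times(\delta,2\delta)\times(t-\delta^2,t+\delta^2)$.

\begin{definition}
Let $1<p<\infty$. The matrix $A$ satisfies $(N)_p$ if there is a constant $C$ such that the solution of (P) obeys $\|\NT(\nabla u)\|_p\le C\|g\|_p$ for all $g\in C_c^\infty(\R^n\times\R)$.
\end{definition}

By density and Fatou's lemma the estimate then holds for all admissible $g\in L^p$. It is invariant under parabolic dilations and translations in time.

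In the elliptic theory, $(N)_2$ goes back to Jerison and Kenig \cite{JK}, who derived it from a Rellich identity. The method applies to real symmetric, transversally independent coefficients, see Kenig and Pipher \cite{KP}. Without symmetry no fixed exponent works for all matrices, and one asks whether each matrix admits \emph{some} $p$. Kenig and Rule \cite{KR} proved this in the plane. In higher dimensions Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP1,HKMP2} proved it for the Dirichlet and regularity problems, leaving the Neumann problem open.

For parabolic equations, $(N)_2$ is due to Brown \cite{Br} for the heat equation on Lipschitz cylinders, and to Nystr\"om \cite{Ny} for real symmetric $A=A(x)$. Auscher, Egert and Nystr\"om \cite{AEN2} built an $L^2$-theory under [H1] and [H2] alone. Their solvability results cover Hermitian matrices $A(x)$, certain block matrices, and small $L^\infty$-perturbations of these. For real $A(x,t)$, the Dirichlet problem \cite{AEN1} and the regularity problem \cite{DPU} are solvable for some $p$. The recent theorem of Dindo\v{s}, Li and Pipher \cite{DLP} on the Neumann problem assumes a small Carleson condition, which also restricts the oscillation in $x$. To our knowledge the basic question has remained open:
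\begin{center}
\emph{Does a real symmetric matrix $A(x,t)$ satisfy $(N)_2$, or at least some $(N)_p$?}
\end{center}
The difficulty is that the Rellich identity contains the term $\int\partial_tu\,\overline{\partial_\lambda u}$, while $\partial_tu$ need not be a function.

We answer this question and find the critical Sobolev exponent. If $A$ is piecewise $H^{\frac12}$ in time, then $(N)_2$ holds, with no regularity in $x$ and no smallness. For $n\ge2$, regularity $H^\alpha$ for all $\alpha<\frac12$ does not imply $(N)_p$ for any $p$. Along the way we obtain a negative answer to the elliptic question above.

The positive result takes its piecewise hypothesis from Achache and Ouhabaz \cite{AO}, who reached the exponent $\frac12$ in Lions' maximal regularity problem, and its proof resembles theirs. They take the operator at the current time $t$ and treat $(\mathcal A(t)-\mathcal A(s))u(s)$ as a remainder. A quadratic estimate bounds this remainder by a Gagliardo integral of $\mathcal A$ times the norm of $u$ in $L^\infty(\V)$. That norm is then controlled on finitely many short intervals, one after the other. Boundary data in $L^2$ are too rough for such a bound, and we work a quarter of a derivative lower. The space $L^4$ replaces $L^\infty$, and an energy estimate for time increments serves as the quadratic estimate. The additional Dini condition of \cite{AO} is not needed here. Fractional time regularity was obtained by related commutator arguments in \cite{DZ,AE}.

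The counterexample has two ingredients. The first is an iteration of shear flows, in the spirit of the laminate constructions of \cite{CFM}. The second is that homogenization in space and time can turn symmetric matrices into non-symmetric ones. This phenomenon is known, see for example \cite{AkO}. We need an explicit version which respects [H1] and produces an arbitrarily large antisymmetric part.

Section \ref{s2} contains the statements. The tools are collected in Section \ref{s3}, and the three main estimates are in Section \ref{s4}. We complete the proofs in Section \ref{s5} and turn to examples in Section \ref{s6}.

\section{Main results}\label{s2}

We begin with the function spaces.

\begin{definition}
Let $Y$ be a Banach space, $I$ an interval and $0<\alpha<1$. A function $F:I\to Y$ belongs to $\dot H^\alpha(I;Y)$ if
\[
[F]^2_{\dot H^\alpha(I;Y)}:=\int_I\int_I\frac{\|F(t)-F(s)\|_Y^2}{|t-s|^{1+2\alpha}}\,ds\,dt<\infty .
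\]
We put $H^\alpha=\dot H^\alpha\cap L^2$. A function on $\R$ is piecewise in $\dot H^\alpha$ if $\R$ splits into finitely many intervals on each of which it is in $\dot H^\alpha$.
\end{definition}

Let $D^\alpha$ be the Fourier multiplier $|\tau|^\alpha$ in the time variable. For functions which are not square integrable in time, $\|D^{\frac12}w\|_2$ is understood as the corresponding multiple of the $\dot H^{\frac12}$-seminorm. We write $w(\lambda)$ for the function $(x,t)\mapsto w(x,\lambda,t)$.

The oscillation of $A$ on an interval $I$ is measured by
\[
\mu_I(x,s)=\int_I\frac{|A(x,t)-A(x,s)|^2}{|t-s|^{3/2}}\,dt,\qquad
\Theta(A,I)=\esssup_{x\in\R^n}\|\mu_I(x,\cdot)\|_{L^2(I)} .
\]
Our general assumption is that there are $-\infty=t_0<t_1<\dots<t_m=\infty$ such that
\begin{equation}\label{hyp}
\Theta(A,I_j)\le\eps_0\quad\text{for } I_j=(t_{j-1},t_j),\ j=1,\dots,m .
\end{equation}
Here $\eps_0\in(0,1]$ depends only on $\kappa$ and $M$. It is fixed in Proposition \ref{key}.

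\begin{theorem}\label{thm1}
Assume {\rm[H1]--[H3]} and \eqref{hyp}. Then $A$ satisfies $(N)_2$. For $g\in C_c^\infty(\R^n\times\R)$ the solution of (P) also satisfies
\begin{equation}\label{rel}
\sup_{\delta>0}\frac1\delta\int_0^\delta\|\nabla u(\lambda)\|_2^2\,d\lambda+\sup_{\lambda\ge0}\|D^{\frac12}u(\lambda)\|_2^2\le C\|g\|_2^2 .
\end{equation}
The constants depend only on $n,\kappa,M$ and $m$.
\end{theorem}

\begin{corollary}\label{cor}
Assume {\rm[H1]--[H3]}. If $t\mapsto A(\cdot,t)$ is piecewise in $\dot H^{\frac12}$ with values in $L^\infty(\R^n)$, then $(N)_2$ and \eqref{rel} hold.
\end{corollary}

\begin{proof}
Let $J$ be one of the pieces. The function
\[
\omega(s)=\int_J\frac{\|A(\cdot,t)-A(\cdot,s)\|_\infty^2}{|t-s|^2}\,dt
\]
is integrable on $J$. For $I\subset J$ and $r>0$, splitting at $|t-s|=r$ gives $\mu_I(x,s)\le r^{\frac12}\omega(s)+16M^2r^{-\frac12}$. Optimizing in $r$ gives $\mu_I\le8M\omega^{\frac12}$, so $\Theta(A,I)^2\le64M^2\int_I\omega$. Hence $J$ splits into finitely many intervals on which $\Theta\le\eps_0$.
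\end{proof}

The exponent $\frac12$ cannot be lowered, even if $p$ is allowed to vary.

\begin{theorem}\label{thm2}
Let $n\ge2$. There is a real matrix $A$ satisfying {\rm[H1]--[H3]} and smooth outside $\{t=0\}$, such that
\[
A-\Id\in H^\alpha(\R;L^\infty(\R^n))\quad\text{for every }\alpha<\tfrac12,
\]
and $(N)_p$ fails for every $p\in(1,\infty)$.
\end{theorem}

We do not treat the case $n=1$ of this statement. The construction has the following elliptic counterpart, in which $\NT$ is defined without the time variable.

\begin{proposition}\label{prop3}
Let $n\ge2$. There is a smooth, bounded, real matrix $A=A(x)$, with symmetric part $\Id$, for which the elliptic Neumann problem is solvable in no $L^p$. More precisely, there are $U_k\in\V$ and $g_k\in L^1\cap L^\infty(\R^n)$ with
\[
\int_\Omega A\nabla U_k\cdot\nabla v=\int_{\R^n}g_k\Tr v\qquad(v\in\V),
\]
such that $\sup_k\|g_k\|_p<\infty$ and $\|\NT(\nabla U_k)\|_p\to\infty$ for every $p\in[1,\infty]$.
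\end{proposition}

\section{Preparatory lemmas}\label{s3}

It is convenient to add a damping term. For $\nu>0$ consider
\begin{equation}\label{damp}
\langle w',v\rangle+\nu(w,v)+\fra(t,w,v)=(k,\Tr v)+(F,\nabla v),\qquad v\in\V,
\end{equation}
where $k\in L^2(\R^n\times\R)$ and $F\in L^2(\Omega\times\R)^{n+1}$ vanish for $t$ near $-\infty$. The forms are now coercive. Hence the solution which vanishes near $-\infty$ belongs to $L^2(\R;\V)\cap H^1(\R;\V')$. By uniqueness, its restriction to $(-\infty,T)$ depends only on the data and the coefficients on $(-\infty,T)$. We refer to this as causality. No constant below depends on $\nu$.

We shall often use the elementary inequality
\begin{equation}\label{trace}
\|v(\cdot,\lambda)\|_{L^2(\R^n)}^2\le2\|v\|_{\Hi}\|\partial_\lambda v\|_{\Hi},\qquad v\in\V,\ \lambda\ge0 .
\end{equation}
The argument in the first lemma goes back to Kaplan \cite{Ka}.

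\begin{lemma}\label{energy}
Assume {\rm[H2]}. The solution of \eqref{damp} satisfies
\[
\|\nabla w\|_2^2+\|D^{\frac12}w\|_2^2\le C(\kappa,M)\big(\|D^{-\frac14}k\|_2^2+\|F\|_2^2\big).
\]
\end{lemma}

\begin{proof}
The left side is finite, since $\|D^{\frac12}w\|_2^2\le\|w'\|_{L^2(\V')}\|w\|_{L^2(\V)}$. Take the Fourier transform of \eqref{damp} in $t$ and test with $\hat w(\tau)$. The integral in $\tau$ of the modulus of the right side is at most
\[
R=\|D^{-\frac14}k\|_2\|D^{\frac14}\Tr w\|_2+\|F\|_2\|\nabla w\|_2 .
\]
Integrating the real part gives $\kappa\|\nabla w\|_2^2\le R$. Multiplying the imaginary part by $\operatorname{sgn}\tau$ and integrating gives $\|D^{\frac12}w\|_2^2\le M\|\nabla w\|_2^2+R$. Finally, \eqref{trace} applied to $\hat w(\tau)$ shows that $\|D^{\frac14}\Tr w\|_2^2\le2\|D^{\frac12}w\|_2\|\nabla w\|_2$. The lemma follows from these three inequalities.
\end{proof}

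For $T\le\infty$ and $\phi\in L^2(-\infty,T)$ put
\[
[\phi]_T^2=\iint_{s<t<T}\frac{|\phi(t)-\phi(s)|^2}{(t-s)^{3/2}}\,ds\,dt .
\]

\begin{lemma}\label{hardy}
There is an absolute constant $C$ such that
\[
\|\phi\|_{L^4(-\infty,T)}^2\le C[\phi]_T^2
\qquad\text{and, if } T<\infty,\qquad
\int_{-\infty}^T\frac{|\phi(s)|^2}{(T-s)^{1/2}}\,ds\le C[\phi]_T^2 .
\]
\end{lemma}

\begin{proof}
If $T<\infty$, reflect $\phi$ evenly at $T$. This multiplies the squared seminorm by at most $4$. The claims are then the Sobolev and Hardy inequalities for $\dot H^{\frac14}(\R)$.
\end{proof}

\begin{lemma}\label{approx}
Assume {\rm[H1]}, {\rm[H2]} and \eqref{hyp}. There are matrices $A_\eta$, $0<\eta<1$, which satisfy these conditions with the same constants and intervals, are Lipschitz in $t$ on each $I_j$ uniformly in $x$, and tend to $A$ in $L^2_{\rm loc}$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $0<\theta<1$. If $I_j=(c-\ell,c+\ell)$, put $\pi_\theta(t)=c+(1-\eta)(t-c)+\eta\ell\theta$. If $I_j$ is unbounded, put $\pi_\theta(t)=t\pm\eta\theta$, with the sign chosen so that $\pi_\theta(I_j)\subset I_j$. On $I_j$ let $A_\eta(x,t)$ be the average of $A(x,\pi_\theta(t))$ against a smooth probability density with compact support in $(0,1)$. The quantity $\Theta^{\frac12}$ is a seminorm. It is invariant under affine changes of the time variable and decreases when the interval shrinks. Minkowski's inequality therefore gives $\Theta(A_\eta,I_j)\le\Theta(A,I_j)$. The other assertions are standard properties of mollification.
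\end{proof}

The next result is quoted from \cite[Section 2]{AEN2}. It is the combination of the semigroup representation of energy solutions with the non-tangential maximal estimate for that semigroup. We use it only to pass from \eqref{rel} to $(N)_2$.

\begin{theorem}[Auscher, Egert, Nystr\"om]\label{AEN}
Assume {\rm[H1]} and {\rm[H2]}. Let $u$ be a weak solution of $\partial_tu=\dv A\nabla u$ in $\Omega\times\R$ with $\nabla u$ and $D^{\frac12}u$ in $L^2(\Omega\times\R)$. Then
\[
\|\NT(\nabla u)\|_2^2\le C(n,\kappa,M)\sup_{\delta>0}\frac1\delta\int_\delta^{2\delta}\big(\|\nabla u(\lambda)\|_2^2+\|D^{\frac12}u(\lambda)\|_2^2\big)\,d\lambda .
\]
\end{theorem}

The last two lemmas serve the counterexamples, and all functions in them are real. Let $\Lambda=(-\Delta_x)^{\frac12}$. For a vector field $b:\R^n\to\R^n$ define the matrix $A_b$ by
\[
A_b\xi=(\xi'+\xi_\lambda b,\ \xi_\lambda-b\cdot\xi'),\qquad \xi=(\xi',\xi_\lambda).
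\]
Its symmetric part is $\Id$. For $n\ge2$ we write $\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. We denote by $\xi\times\zeta$ the cross product in the coordinates $(x_1,x_2,\lambda)$, with all other components equal to zero.

\begin{lemma}\label{null}
Let $n\ge2$ and let $\Phi$ be smooth on $\overline\Omega$ with bounded gradient. Put $\psi=\Phi(\cdot,0)$, $b=\nabla^\perp\psi$ and $A^\Phi\xi=\xi+\nabla\Phi\times\xi$. If $f\in C_c^\infty(\R^n)$ and $U=e^{-\lambda\Lambda}f$, then $U\in\V$ and
\[
\int_\Omega A^\Phi\nabla U\cdot\nabla v=\int_{\R^n}(\Lambda f+b\cdot\nabla f)\Tr v,\qquad v\in\V .
\]
If $\Phi$ does not depend on $\lambda$, then $A^\Phi=A_b$.
\end{lemma}

\begin{proof}
The function $U$ is harmonic and smooth up to the boundary. It lies in $\V$ by Plancherel's theorem, because $|\xi|^{-1}$ is locally integrable for $n\ge2$. The field $\nabla\Phi\times\nabla U$ is divergence free, and its last component at $\lambda=0$ is $-b\cdot\nabla f$. The divergence theorem gives the identity for $v\in C_c^\infty(\overline\Omega)$, and such $v$ are dense in $\V$. The last assertion follows by writing out the cross product.
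\end{proof}

\begin{lemma}\label{hom}
Let $K\ge1$, and let $b\in C_c^\infty(\R^n;\R^n)$ satisfy $|b|\le K$. There are real matrices $B_\eps(x,t)$, smooth with bounded derivatives, with the following properties.\\
1) They satisfy {\rm[H1]--[H3]} with constants depending only on $n$ and $K$.\\
2) For admissible $g$, the solution $u_\eps$ of (P) for $B_\eps$ converges weakly in $L^2_{\rm loc}(\R;\V)$, as $\eps\to0$, to the solution of (P) for $A_b$.
\end{lemma}

\begin{proof}
Write $\av{\cdot}$ for the mean of a $2\pi$-periodic function. For $0<\rho<1$ put
\[
\phi(y)=\rho\sin y,\qquad a=\frac{1-\phi}{1+\phi'},\qquad L=\av{a}-1=(1-\rho^2)^{-\frac12}-1 .
\]
Choose $\rho$ so that $L=2K^2$, and let
\[
\sigma=\frac{a\phi'}{L},\qquad\gamma=\frac\sigma a+\sigma' .
\]
From $a\phi'=1-\phi-a$ we get $\av{a\phi'}=-L$. Multiplying the same identity by $\phi'$ gives $\av{a\phi'^2}=L$. Consequently
\begin{equation}\label{means}
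\av{\sigma}=-1,\qquad\av{\gamma(1-\phi)}=\av{\sigma\phi'}=1,\qquad\av{\gamma\sigma}=\frac1L .
\end{equation}
With $y_i=x_i/\e^{}\!$\relax%
\end{proof}
\end{document}% Complete text. It replaces the version that broke off in the proof of Lemma 3.6.
\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NT}{\widetilde{N}}
\newcommand{\av}[1]{\langle #1\rangle_{\rm per}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
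\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The parabolic Neumann problem with $H^{\frac12}$-regularity in time}
\author{}
\date{}
\maketitle

\begin{abstract}
We study the Neumann problem
\[
\left\{
\begin{array}{rcll}
\partial_t u-\dv(A(x,t)\nabla u)&=&0 &\text{in } \R^{n+1}_+\times\R,\\
\partial_{\nu_A}u&=&g &\text{on } \R^n\times\R,
\end{array}
\right.
\]
for Hermitian coefficients which are independent of the transversal variable and merely measurable in $x$. Solvability for $g\in L^2$ is known when $A$ does not depend on time. We prove that it persists when $A$ is piecewise $H^{\frac12}$ in $t$. The exponent is optimal: for $n\ge2$ there is a real symmetric matrix, of class $H^\alpha$ in time for every $\alpha<\frac12$, for which the problem is solvable in no $L^p$. The construction also gives a real non-symmetric, transversally independent matrix for which the elliptic Neumann problem is solvable in no $L^p$.
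\vspace{.5cm}

\noindent\textbf{keywords:} Neumann problem, non-autonomous parabolic equations, Rellich estimate, Sobolev regularity
\end{abstract}

\section{Introduction}\label{s1}

Let $n\ge1$ and $\Omega=\{X=(x,\lambda): x\in\R^n,\ \lambda>0\}$. Put $\Hi=L^2(\Omega)$ and $\V=H^1(\Omega)$, and let $\V'$ be the anti-dual of $\V$. We write $\nabla=(\nabla_x,\partial_\lambda)$, and $\Tr$ for the trace on $\{\lambda=0\}$. A measurable function $A$ on $\Omega\times\R$, with values in the complex $(n+1)\times(n+1)$ matrices, defines the forms
\[
\fra(t,u,v)=\int_\Omega A(X,t)\nabla u\cdot\overline{\nabla v}\,dX,\qquad u,v\in\V .
\]
The following conditions will be used.
\begin{itemize}
\item{} [H1]: $A=A(x,t)$ does not depend on $\lambda$ (transversal independence),
\item{} [H2]: $|A|\le M$ and $\re A\xi\cdot\overline\xi\ge\kappa|\xi|^2$ for some $\kappa,M>0$ (ellipticity),
\item{} [H3]: $A=A^*$ (symmetry).
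\end{itemize}
The Neumann problem for $\partial_t-\dv A\nabla$ with datum $g$ is
\begin{equation}\tag{P}
\langle u'(t),v\rangle+\fra(t,u(t),v)=\int_{\R^n}g(x,t)\,\overline{\Tr v}\,dx,\qquad v\in\V .
\end{equation}
Call $g\in L^2(\R^n\times\R)$ \emph{admissible} if it vanishes outside a bounded time interval. For such $g$, Lions' theorem \cite{Li} provides exactly one solution $u\in L^2_{\rm loc}(\R;\V)\cap H^1_{\rm loc}(\R;\V')$ which vanishes for $t$ near $-\infty$. This is what we mean by the solution of (P).

The behaviour of $\nabla u$ at the boundary is measured by the non-tangential maximal function
\[
\NT F(x,t)=\sup_{\delta>0}\Big(\frac1{|W_\delta|}\int_{W_\delta(x,t)}|F|^2\Big)^{\frac12},
\]
where $W_\delta(x,t)=B(x,\delta)\times(\delta,2\delta)\times(t-\delta^2,t+\delta^2)$.

\begin{definition}
Let $1<p<\infty$. The matrix $A$ satisfies $(N)_p$ if there is a constant $C$ such that the solution of (P) obeys $\|\NT(\nabla u)\|_p\le C\|g\|_p$ for all $g\in C_c^\infty(\R^n\times\R)$.
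\end{definition}

By density and Fatou's lemma the estimate then holds for all admissible $g\in L^p$. It is invariant under parabolic dilations and translations in time.

In the elliptic theory, $(N)_2$ goes back to Jerison and Kenig \cite{JK}, who derived it from a Rellich identity. The method applies to real symmetric, transversally independent coefficients, see Kenig and Pipher \cite{KP}. Without symmetry no fixed exponent works for all matrices, and one asks whether each matrix admits \emph{some} $p$. Kenig and Rule \cite{KR} proved this in the plane. In higher dimensions Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP1,HKMP2} proved it for the Dirichlet and regularity problems, leaving the Neumann problem open.

For parabolic equations, $(N)_2$ is due to Brown \cite{Br} for the heat equation on Lipschitz cylinders, and to Nystr\"om \cite{Ny} for real symmetric $A=A(x)$. Auscher, Egert and Nystr\"om \cite{AEN2} built an $L^2$-theory under [H1] and [H2] alone. Their solvability results cover Hermitian matrices $A(x)$, certain block matrices, and small $L^\infty$-perturbations of these. For real $A(x,t)$, the Dirichlet problem \cite{AEN1} and the regularity problem \cite{DPU} are solvable for some $p$. The recent theorem of Dindo\v{s}, Li and Pipher \cite{DLP} on the Neumann problem assumes a small Carleson condition, which also restricts the oscillation in $x$. To our knowledge the basic question has remained open:
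\begin{center}
\emph{Does a real symmetric matrix $A(x,t)$ satisfy $(N)_2$, or at least some $(N)_p$?}
\end{center}
The difficulty is that the Rellich identity contains the term $\int\partial_tu\,\overline{\partial_\lambda u}$, while $\partial_tu$ need not be a function.

We answer this question and find the critical Sobolev exponent. If $A$ is piecewise $H^{\frac12}$ in time, then $(N)_2$ holds, with no regularity in $x$ and no smallness. For $n\ge2$, regularity $H^\alpha$ for all $\alpha<\frac12$ does not imply $(N)_p$ for any $p$. Along the way we obtain a negative answer to the elliptic question above, which we have not seen in the literature.

The positive result takes its piecewise hypothesis from Achache and Ouhabaz \cite{AO}, who reached the exponent $\frac12$ in Lions' maximal regularity problem, and its proof resembles theirs. They take the operator $\mathcal A(t)$ at the current time and treat $(\mathcal A(t)-\mathcal A(s))u(s)$ as a remainder. A quadratic estimate bounds this remainder by a Gagliardo integral of $\mathcal A$ times the norm of $u$ in $L^\infty(\V)$. That norm is then controlled on finitely many short intervals, one after the other. Boundary data in $L^2$ are too rough for such a bound, and we work a quarter of a derivative lower. The space $L^4$ replaces $L^\infty$, and an energy estimate for time increments serves as the quadratic estimate. The additional Dini condition of \cite{AO} is not needed here. Fractional time regularity was obtained by related commutator arguments in \cite{DZ,AE}.

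The counterexample has two ingredients. The first is an iteration of shear flows, in the spirit of the laminate constructions of \cite{CFM}. The second is that homogenization in space and time can turn symmetric matrices into non-symmetric ones. This phenomenon is known, see for example \cite{AkO}. We need an explicit version which respects [H1] and produces an arbitrarily large antisymmetric part.

Section \ref{s2} contains the statements. The tools are collected in Section \ref{s3}, and the three main estimates are in Section \ref{s4}. We complete the proofs in Section \ref{s5} and turn to examples in Section \ref{s6}.

\section{Main results}\label{s2}

We begin with the function spaces.

\begin{definition}
Let $Y$ be a Banach space, $I$ an interval and $0<\alpha<1$. A function $F:I\to Y$ belongs to $\dot H^\alpha(I;Y)$ if
\[
[F]^2_{\dot H^\alpha(I;Y)}:=\int_I\int_I\frac{\|F(t)-F(s)\|_Y^2}{|t-s|^{1+2\alpha}}\,ds\,dt<\infty .
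\]
We put $H^\alpha=\dot H^\alpha\cap L^2$. A function on $\R$ is piecewise in $\dot H^\alpha$ if $\R$ splits into finitely many intervals on each of which it is in $\dot H^\alpha$.
\end{definition}

Let $D^\alpha$ be the Fourier multiplier $|\tau|^\alpha$ in the time variable. For functions which are not square integrable in time, $\|D^{\frac12}w\|_2$ is understood as the corresponding multiple of the $\dot H^{\frac12}$-seminorm. We write $w(\lambda)$ for the function $(x,t)\mapsto w(x,\lambda,t)$.

The oscillation of $A$ on an interval $I$ is measured by
\[
\mu_I(x,s)=\int_I\frac{|A(x,t)-A(x,s)|^2}{|t-s|^{3/2}}\,dt,\qquad
\Theta(A,I)=\esssup_{x\in\R^n}\|\mu_I(x,\cdot)\|_{L^2(I)} .
\]
Our general assumption is that there are $-\infty=t_0<t_1<\dots<t_m=\infty$ such that
\begin{equation}\label{hyp}
\Theta(A,I_j)\le\eps_0\quad\text{for } I_j=(t_{j-1},t_j),\ j=1,\dots,m .
\end{equation}
Here $\eps_0\in(0,1]$ depends only on $\kappa$ and $M$. It is fixed in Proposition \ref{key}.

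\begin{theorem}\label{thm1}
Assume {\rm[H1]--[H3]} and \eqref{hyp}. Then $A$ satisfies $(N)_2$. For $g\in C_c^\infty(\R^n\times\R)$ the solution of (P) also satisfies
\begin{equation}\label{rel}
\sup_{\delta>0}\frac1\delta\int_0^\delta\|\nabla u(\lambda)\|_2^2\,d\lambda+\sup_{\lambda\ge0}\|D^{\frac12}u(\lambda)\|_2^2\le C\|g\|_2^2 .
\end{equation}
The constants depend only on $n,\kappa,M$ and $m$.
\end{theorem}

\begin{corollary}\label{cor}
Assume {\rm[H1]--[H3]}. If $t\mapsto A(\cdot,t)$ is piecewise in $\dot H^{\frac12}$ with values in $L^\infty(\R^n)$, then $(N)_2$ and \eqref{rel} hold.
\end{corollary}

\begin{proof}
Let $J$ be one of the pieces. The function
\[
\omega(s)=\int_J\frac{\|A(\cdot,t)-A(\cdot,s)\|_\infty^2}{|t-s|^2}\,dt
\]
is integrable on $J$. For $I\subset J$ and $r>0$, splitting at $|t-s|=r$ gives $\mu_I(x,s)\le r^{\frac12}\omega(s)+16M^2r^{-\frac12}$. Optimizing in $r$ gives $\mu_I\le8M\omega^{\frac12}$, so $\Theta(A,I)^2\le64M^2\int_I\omega$. Hence $J$ splits into finitely many intervals on which $\Theta\le\eps_0$.
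\end{proof}

The exponent $\frac12$ cannot be lowered, even if $p$ is allowed to vary.

\begin{theorem}\label{thm2}
Let $n\ge2$. There is a real matrix $A$ satisfying {\rm[H1]--[H3]} and smooth outside $\{t=0\}$, such that
\[
A-\Id\in H^\alpha(\R;L^\infty(\R^n))\quad\text{for every }\alpha<\tfrac12,
\]
and $(N)_p$ fails for every $p\in(1,\infty)$.
\end{theorem}

We do not treat the case $n=1$ of this statement. The construction has the following elliptic counterpart, in which $\NT$ is defined without the time variable.

\begin{proposition}\label{prop3}
Let $n\ge2$. There is a smooth, bounded, real matrix $A=A(x)$, with symmetric part $\Id$, for which the elliptic Neumann problem is solvable in no $L^p$. More precisely, there are $U_k\in\V$ and $g_k\in L^1\cap L^\infty(\R^n)$ with
\[
\int_\Omega A\nabla U_k\cdot\nabla v=\int_{\R^n}g_k\Tr v\qquad(v\in\V),
\]
such that $\sup_k\|g_k\|_p<\infty$ and $\|\NT(\nabla U_k)\|_p\to\infty$ for every $p\in[1,\infty]$.
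\end{proposition}

\section{Preparatory lemmas}\label{s3}

It is convenient to add a damping term. For $\nu>0$ consider
\begin{equation}\label{damp}
\langle w',v\rangle+\nu(w,v)+\fra(t,w,v)=(k,\Tr v)+(F,\nabla v),\qquad v\in\V,
\end{equation}
where $k\in L^2(\R^n\times\R)$ and $F\in L^2(\Omega\times\R)^{n+1}$ vanish for $t$ near $-\infty$. The forms are now coercive. Hence the solution which vanishes near $-\infty$ belongs to $L^2(\R;\V)\cap H^1(\R;\V')$. By uniqueness, its restriction to $(-\infty,T)$ depends only on the data and the coefficients on $(-\infty,T)$. We refer to this property, which (P) shares, as causality. The constants in our estimates do not depend on $\nu$.

We shall often use the elementary inequality
\begin{equation}\label{trace}
\|v(\cdot,\lambda)\|_{L^2(\R^n)}^2\le2\|v\|_{\Hi}\|\partial_\lambda v\|_{\Hi},\qquad v\in\V,\ \lambda\ge0 .
\end{equation}
The argument in the first lemma goes back to Kaplan \cite{Ka}.

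\begin{lemma}\label{energy}
Assume {\rm[H2]}. The solution of \eqref{damp} satisfies
\[
\|\nabla w\|_2^2+\|D^{\frac12}w\|_2^2\le C(\kappa,M)\big(\|D^{-\frac14}k\|_2^2+\|F\|_2^2\big).
\]
\end{lemma}

\begin{proof}
The left side is finite, since $\|D^{\frac12}w\|_2^2\le\|w'\|_{L^2(\V')}\|w\|_{L^2(\V)}$. Take the Fourier transform of \eqref{damp} in $t$ and test with $\hat w(\tau)$. The integral in $\tau$ of the modulus of the right side is at most
\[
R=\|D^{-\frac14}k\|_2\|D^{\frac14}\Tr w\|_2+\|F\|_2\|\nabla w\|_2 .
\]
Integrating the real part gives $\kappa\|\nabla w\|_2^2\le R$. Multiplying the imaginary part by $\operatorname{sgn}\tau$ and integrating gives $\|D^{\frac12}w\|_2^2\le M\|\nabla w\|_2^2+R$. Finally, \eqref{trace} applied to $\hat w(\tau)$ shows that $\|D^{\frac14}\Tr w\|_2^2\le2\|D^{\frac12}w\|_2\|\nabla w\|_2$. The lemma follows from these three inequalities.
\end{proof}

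For $T\le\infty$ and $\phi\in L^2(-\infty,T)$ put
\[
[\phi]_T^2=\iint_{s<t<T}\frac{|\phi(t)-\phi(s)|^2}{(t-s)^{3/2}}\,ds\,dt .
\]

\begin{lemma}\label{hardy}
There is an absolute constant $C$ such that
\[
\|\phi\|_{L^4(-\infty,T)}^2\le C[\phi]_T^2
\qquad\text{and, if } T<\infty,\qquad
\int_{-\infty}^T\frac{|\phi(s)|^2}{(T-s)^{1/2}}\,ds\le C[\phi]_T^2 .
\]
\end{lemma}

\begin{proof}
If $T<\infty$, reflect $\phi$ evenly at $T$. This multiplies the squared seminorm by at most $4$. The claims are then the Sobolev and Hardy inequalities for $\dot H^{\frac14}(\R)$.
\end{proof}

\begin{lemma}\label{approx}
Assume {\rm[H1]}, {\rm[H2]} and \eqref{hyp}. There are matrices $A_\eta$, $0<\eta<1$, which satisfy these conditions with the same constants and intervals, are Lipschitz in $t$ on each $I_j$ uniformly in $x$, and tend to $A$ in $L^2_{\rm loc}$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $0<\theta<1$. If $I_j=(c-\ell,c+\ell)$, put $\pi_\theta(t)=c+(1-\eta)(t-c)+\eta\ell\theta$. If $I_j$ is unbounded, put $\pi_\theta(t)=t\pm\eta\theta$, with the sign chosen so that $\pi_\theta(I_j)\subset I_j$. On $I_j$ let $A_\eta(x,t)$ be the average of $A(x,\pi_\theta(t))$ against a smooth probability density with compact support in $(0,1)$. The quantity $\Theta^{\frac12}$ is a seminorm. It is invariant under affine changes of the time variable and decreases when the interval shrinks. Minkowski's inequality therefore gives $\Theta(A_\eta,I_j)\le\Theta(A,I_j)$. The other assertions are standard properties of mollification.
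\end{proof}

The next result is quoted from \cite[Section 2]{AEN2}. It is the combination of the semigroup representation of energy solutions with the non-tangential maximal estimate for that semigroup. We use it only to pass from \eqref{rel} to $(N)_2$.

\begin{theorem}[Auscher, Egert, Nystr\"om]\label{AEN}
Assume {\rm[H1]} and {\rm[H2]}. Let $u$ be a weak solution of $\partial_tu=\dv A\nabla u$ in $\Omega\times\R$ with $\nabla u$ and $D^{\frac12}u$ in $L^2(\Omega\times\R)$. Then
\[
\|\NT(\nabla u)\|_2^2\le C(n,\kappa,M)\sup_{\delta>0}\frac1\delta\int_\delta^{2\delta}\big(\|\nabla u(\lambda)\|_2^2+\|D^{\frac12}u(\lambda)\|_2^2\big)\,d\lambda .
\]
\end{theorem}

The last two lemmas serve the counterexamples, and all functions in them are real. Let $\Lambda=(-\Delta_x)^{\frac12}$. For a vector field $b:\R^n\to\R^n$ define the matrix $A_b$ by
\[
A_b\xi=(\xi'+\xi_\lambda b,\ \xi_\lambda-b\cdot\xi'),\qquad \xi=(\xi',\xi_\lambda).
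\]
Its symmetric part is $\Id$. For $n\ge2$ we write $\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. We denote by $\xi\times\zeta$ the cross product in the coordinates $(x_1,x_2,\lambda)$, with all other components equal to zero.

\begin{lemma}\label{null}
Let $n\ge2$ and let $\Phi$ be smooth on $\overline\Omega$ with bounded gradient. Put $\psi=\Phi(\cdot,0)$, $b=\nabla^\perp\psi$ and $A^\Phi\xi=\xi+\nabla\Phi\times\xi$. If $f\in C_c^\infty(\R^n)$ and $U=e^{-\lambda\Lambda}f$, then $U\in\V$ and
\[
\int_\Omega A^\Phi\nabla U\cdot\nabla v=\int_{\R^n}(\Lambda f+b\cdot\nabla f)\Tr v,\qquad v\in\V .
\]
If $\Phi$ does not depend on $\lambda$, then $A^\Phi=A_b$.
\end{lemma}

\begin{proof}
The function $U$ is harmonic and smooth up to the boundary. It lies in $\V$ by Plancherel's theorem, because $|\xi|^{-1}$ is locally integrable for $n\ge2$. The field $\nabla\Phi\times\nabla U$ is divergence free, and its last component at $\lambda=0$ is $-b\cdot\nabla f$. The divergence theorem gives the identity for $v\in C_c^\infty(\overline\Omega)$, and such $v$ are dense in $\V$. The last assertion follows by writing out the cross product.
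\end{proof}

\begin{lemma}\label{hom}
Let $K\ge1$, and let $b\in C_c^\infty(\R^n;\R^n)$ satisfy $|b|\le K$. There are real matrices $B_\eps(x,t)$, smooth with bounded derivatives, with the following properties.\\
1) They satisfy {\rm[H1]--[H3]} with constants depending only on $n$ and $K$.\\
2) For admissible $g$, the solution $u_\eps$ of (P) for $B_\eps$ converges weakly in $L^2_{\rm loc}(\R;\V)$, as $\eps\to0$, to the solution of (P) for $A_b$.
\end{lemma}

\begin{proof}
Write $\av{\cdot}$ for the mean of a $2\pi$-periodic function. For $0<\rho<1$ put
\[
\phi(y)=\rho\sin y,\qquad a=\frac{1-\phi}{1+\phi'},\qquad L=\av{a}-1=(1-\rho^2)^{-\frac12}-1 .
\]
Choose $\rho$ so that $L=2K^2$, and let
\[
\sigma=\frac{a\phi'}{L},\qquad\gamma=\frac\sigma a+\sigma' .
\]
From $a\phi'=1-\phi-a$ we get $\av{a\phi'}=-L$. Multiplying the same identity by $\phi'$ gives $\av{a(\phi')^2}=L$. Consequently
\begin{equation}\label{means}
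\av{\sigma}=-1,\qquad\av{\gamma(1-\phi)}=\av{\sigma\phi'}=1,\qquad\av{\gamma\sigma}=\frac1L .
\end{equation}
With $y_i=x_i/\eps+t/\eps^2$, let $B_\eps$ be the symmetric matrix of the quadratic form
\[
B_\eps\xi\cdot\xi=\sum_{i=1}^na(y_i)\big(\xi_i+b_i(x)\gamma(y_i)\xi_\lambda\big)^2+\Big(1-\frac{|b(x)|^2}L\Big)\xi_\lambda^2 .
\]
Since $a$ is positive and $|b|^2/L\le\frac12$, assertion 1) holds.

For 2) we use oscillating test functions, see \cite{BLP}. The family $u_\eps$ is bounded in $L^2_{\rm loc}(\R;\V)\cap H^1_{\rm loc}(\R;\V')$. Let $u$ be the weak limit of a subsequence. By the Aubin--Lions lemma the convergence is strong in $L^2_{\rm loc}(\overline\Omega\times\R)$. By \eqref{trace}, applied after a cut-off, the traces also converge strongly in $L^2_{\rm loc}$.

Given $v\in C_c^\infty(\overline\Omega\times\R)$, put
\[
c_i(X,t,y)=\phi(y)\,\partial_iv-(1+\sigma(y))\,b_i\,\partial_\lambda v,\qquad
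v_\eps=v+\eps\sum_{i=1}^nc_i(X,t,y_i).
\]
Each $c_i$ has mean zero in $y$. Below, $c_i$ and its partial derivatives are evaluated at $y=y_i$, and the errors $O(\eps)$ are uniform and have fixed compact support. Using $a(1+\phi')=1-\phi$ and $a(\gamma-\sigma')=\sigma$, we find
\begin{align*}
\partial_tv_\eps&=\partial_tv+\eps^{-1}\sum_i\partial_yc_i+O(\eps),\\
(B_\eps\nabla v_\eps)_i&=(1-\phi)\partial_iv+\sigma b_i\partial_\lambda v+O(\eps)
=\partial_iv-b_i\partial_\lambda v-c_i+O(\eps),\\
(B_\eps\nabla v_\eps)_\lambda&=\sum_ib_i\gamma(y_i)(B_\eps\nabla v_\eps)_i+\Big(1-\frac{|b|^2}L\Big)\partial_\lambda v+O(\eps)\\
&=\partial_\lambda v+b\cdot\nabla_xv+\sum_id_i(X,t,y_i)+O(\eps).
\end{align*}
Here the $d_i$ are smooth, compactly supported in $(X,t)$, and of mean zero in $y$ by \eqref{means}. Note that $(\nabla_xv-b\,\partial_\lambda v,\ \partial_\lambda v+b\cdot\nabla_xv)=A_b^T\nabla v$.

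Insert these formulas in the identity
\[
-\iint u_\eps\partial_tv_\eps+\iint\nabla u_\eps\cdot B_\eps\nabla v_\eps=\iint g\Tr v_\eps .
\]
An integration by parts gives $-\iint c_i\,\partial_iu_\eps=\iint u_\eps(\eps^{-1}\partial_yc_i+\partial_{x_i}c_i)$, so the terms of order $\eps^{-1}$ cancel. Integrate $\iint d_i\,\partial_\lambda u_\eps$ by parts in $\lambda$. Every remaining oscillating term pairs $u_\eps$ or $\Tr u_\eps$ with a function which tends weakly to zero. In the limit,
\[
-\iint u\,\partial_tv+\iint A_b\nabla u\cdot\nabla v=\iint g\Tr v .
\]
Thus $u$ is the solution of (P) for $A_b$, and by uniqueness the whole family converges.
\end{proof}

\section{Key estimates}\label{sec4}\label{s4}

The first estimate gains a quarter of a time derivative over Lemma \ref{energy}. Its proof resembles the argument of \cite{AO}. Symmetry is not used.

\begin{proposition}\label{key}
Assume {\rm[H1]}, {\rm[H2]} and \eqref{hyp}, with $\eps_0=\eps_0(\kappa,M)$ small enough. Let $g$ be admissible and let $u$ solve \eqref{damp} with $k=g$ and $F=0$. Then
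\begin{equation}\label{quarter}
\|D^{\frac14}\nabla u\|_2+\|D^{\frac34}u\|_2\le C(\kappa,M,m)\|g\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $A$ is Lipschitz in $t$ on each $I_j$, uniformly in $x$. For $h>0$ put $u_h(t)=u(t)-u(t-h)$, and define $g_h$ likewise. Then $u_h$ solves \eqref{damp} with the matrix $A(t)$ and with
\[
k=g_h,\qquad F(t)=-\big(A(t)-A(t-h)\big)\nabla u(t-h).
\]
By causality, replacing $F$ by $1_{\{t<T\}}F$ does not change $u_h$ on $(-\infty,T)$. Apply Lemma \ref{energy} to the truncated problem and integrate against $h^{-3/2}\,dh$. There is a constant $c_0>0$ with
\begin{equation}\label{c0}
\int_0^\infty|1-e^{-ih\tau}|^2h^{-\frac32}\,dh=c_0|\tau|^{\frac12},
\end{equation}
so the contribution of $g_h$ is a multiple of $\|g\|_2^2$. Hence, for all $T\le\infty$,
\begin{equation}\label{ZS}
Z(T):=\int_\Omega[\nabla u(X,\cdot)]_T^2\,dX\le C\|g\|_2^2+C\,S(T),
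\end{equation}
where
\[
S(T)=\int_\Omega\iint_{s<t<T}\frac{|A(x,t)-A(x,s)|^2}{(t-s)^{3/2}}\,|\nabla u(X,s)|^2\,ds\,dt\,dX .
\]

We split $S(t_j)$ according to the interval $I_i$, $i\le j$, which contains $s$. By the Cauchy--Schwarz inequality and Lemma \ref{hardy}, the part where also $t\in I_i$ is at most
\begin{equation}\label{diag}
\int_\Omega\int_{I_i}\mu_{I_i}(x,s)|\nabla u(X,s)|^2\,ds\,dX
\le\eps_0\int_\Omega\|\nabla u(X,\cdot)\|_{L^4(I_i)}^2\,dX\le C\eps_0Z(t_i).
\end{equation}
The part where $t>t_i$ occurs only for $i<j$. By Lemma \ref{hardy} it is at most
\[
8M^2\int_\Omega\int_{I_i}\frac{|\nabla u(X,s)|^2}{(t_i-s)^{1/2}}\,ds\,dX\le CZ(t_i).
\]
Therefore
\begin{equation}\label{rec}
S(t_j)\le C\eps_0Z(t_j)+C\sum_{i<j}Z(t_i),
\end{equation}
with $C$ depending only on $\kappa$ and $M$.

The Lipschitz assumption makes each $\mu_{I_i}$ bounded, so the left side of \eqref{diag} is finite. By induction on $j$, all $Z(t_j)$ are finite. We now fix $\eps_0$ so small that the term containing $Z(t_j)$ can be absorbed when \eqref{rec} is inserted in \eqref{ZS}. This gives
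\[
Z(t_j)\le C\|g\|_2^2+C\sum_{i<j}Z(t_i).
\]
Hence $Z(t_j)\le C_m\|g\|_2^2$ for all $j$, and \eqref{rec} gives $S(\infty)\le C_m\|g\|_2^2$. Applying Lemma \ref{energy} to $u_h$ without truncation, we obtain
\[
\int_0^\infty\big(\|\nabla u_h\|_2^2+\|D^{\frac12}u_h\|_2^2\big)h^{-\frac32}\,dh\le C_m\|g\|_2^2 .
\]
By \eqref{c0} this is \eqref{quarter}.

For general $A$, let $u_\eta$ be the solution for the matrix $A_\eta$ of Lemma \ref{approx}. The difference $u_\eta-u$ solves \eqref{damp} for $A_\eta$, with $k=0$ and $F=(A-A_\eta)\nabla u$. This $F$ tends to zero in $L^2$. By Lemma \ref{energy}, $\nabla u_\eta\to\nabla u$ and $D^{\frac12}u_\eta\to D^{\frac12}u$ in $L^2$. Fatou's lemma on the Fourier side gives \eqref{quarter}.
\end{proof}

Next comes a Rellich inequality. We use translations in place of derivatives, as in Savar\'e \cite{Sa}, so that no regularity up to the boundary is needed.

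\begin{proposition}\label{rellich}
Assume {\rm[H1]--[H3]}. Let $g$ be admissible and let $u$ solve \eqref{damp} with $k=g$ and $F=0$. For all $\delta>0$,
\[
\frac1\delta\int_0^\delta\|\nabla u(\lambda)\|_2^2\,d\lambda\le C(\kappa)\big(\|g\|_2^2+\|D^{\frac34}u\|_2\|D^{\frac14}\nabla u\|_2\big).
\]
\end{proposition}

\begin{proof}
Denote the left side by $Y$. Put $u^\delta(x,\lambda,t)=u(x,\lambda+\delta,t)$ and $v=u^\delta-u$, so that $v\in L^2(\R;\V)$. The form
\[
q(u,v)=\int_\R\big(\fra(t,u,v)+\nu(u,v)\big)\,dt
\]
is Hermitian and non-negative. By [H1], $q(u,u)-q(u^\delta,u^\delta)$ is the part of $q(u,u)$ which comes from $0<\lambda<\delta$. Hence
\[
-2\re q(u,v)=q(u,u)-q(u^\delta,u^\delta)+q(v,v)\ge\kappa\delta Y .
\]
On the other hand, the equation and Plancherel's theorem give
\[
q(u,v)=\int_\R(g,\Tr v)\,dt-\int_\R i\tau\,(\hat u(\tau),\hat v(\tau))\,d\tau .
\]
Since $v=\int_0^\delta\partial_\lambda u^r\,dr$, we have $\|\Tr v\|_2\le\delta Y^{\frac12}$ and $\|\hat v(\tau)\|_\Hi\le\delta\|\partial_\lambda\hat u(\tau)\|_\Hi$. It follows that
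\[
\kappa Y\le2\|g\|_2Y^{\frac12}+2\|D^{\frac34}u\|_2\|D^{\frac14}\nabla u\|_2,
\]
which proves the claim.
\end{proof}

The third estimate goes in the opposite direction. Let $Q=(0,1)^n$.

\begin{proposition}\label{shear}
Let $n\ge2$. There is $K\ge1$ such that for every $k\ge0$ one can find real $f_k,\psi_k\in C_c^\infty(Q)$ with the following properties. If $b_k=\nabla^\perp\psi_k$ and $g_k=\Lambda f_k+b_k\cdot\nabla f_k$, then
\[
\|\nabla\psi_k\|_\infty\le K,\qquad\|g_k\|_1+\|g_k\|_\infty\le K,\qquad\|\nabla f_k\|_1\ge2^k .
\]
\end{proposition}

\begin{proof}
Fix a smooth, odd, $1$-periodic function $\Psi\ne0$ which vanishes on $E=(-\frac14,\frac14)+\mathbb Z$. Let $\Lambda_1=(-d^2/dy^2)^{\frac12}$ act on $1$-periodic functions. Let $\chi$ be the solution with mean zero of $\Lambda_1\chi=-\Psi'$. Then $\chi'$ is odd, and it is the conjugate function of $\Psi'$. Thus $\Psi'+i\chi'$ is the boundary value of a non-zero holomorphic function in the disc, and it cannot vanish on an arc. So $\chi'$ is not identically zero on $E$. After multiplying $\Psi$ by a constant we have
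\begin{equation}\label{four}
\int_{-1/4}^{1/4}|\chi'(y)|\,dy=4 .
\end{equation}

Write $\|\cdot\|_*=\|\cdot\|_1+\|\cdot\|_\infty$. We construct $f_k,\psi_k$ and open sets $G_k\subset Q$ such that
\begin{gather*}
\psi_k=0\ \text{on } G_k,\qquad|\nabla\psi_k|\le\|\Psi'\|_\infty+1,\qquad\|g_k-g_{k-1}\|_*\le2^{-k}\quad(k\ge1),\\
\int_{G_k}|\partial_if_k|\ge2^k,\qquad\text{where $i=1$ for even $k$ and $i=2$ for odd $k$.}
\end{gather*}
Start with $\psi_0=0$, $G_0=Q$ and any $f_0\in C_c^\infty(Q)$ with $\|\partial_1f_0\|_1=1$. Then $\|g_0\|_*<\infty$, so the construction proves the proposition.

Suppose that $k$ is even, and drop the index $k$. Choose $\eta\in C_c^\infty(G)$ with $0\le\eta\le1$ such that $\zeta=\eta\,\partial_1f$ satisfies $\|\zeta\|_1\ge\frac34\,2^k$. Put
\[
f^\eps=f+\eps\zeta\,\chi(x_2/\eps),\qquad
\psi^\eps=\psi+\eps\eta\,\Psi(x_2/\eps),\qquad
G^\eps=\{x\in G: x_2/\eps\in E\}.
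\]
Then $\psi^\eps=0$ on $G^\eps$. Outside the support of $\eta$, the functions $f$ and $\psi$ are unchanged. On this support $\nabla\psi=0$, so there $|\nabla\psi^\eps|\le\|\Psi'\|_\infty+O(\eps)$ and
\[
b^\eps:=\nabla^\perp\psi^\eps=\eta\,\Psi'(x_2/\eps)e_1+O(\eps),\qquad
\nabla f^\eps=\nabla f+\zeta\,\chi'(x_2/\eps)e_2+O(\eps).
\]
Consequently
\begin{equation}\label{drift}
\big\|b^\eps\cdot\nabla f^\eps-b\cdot\nabla f-\zeta\,\Psi'(x_2/\eps)\big\|_*=O(\eps).
\end{equation}

We claim that
\begin{equation}\label{diff}
\big\|\Lambda(f^\eps-f)+\zeta\,\Psi'(x_2/\eps)\big\|_*=O(\eps).
\end{equation}
For $w\in\R^n$ we have $\big||\xi+w|-|w|\big|\le|\xi|$, and therefore
\[
\big\|\Lambda(\zeta e^{iw\cdot x})-|w|\,\zeta e^{iw\cdot x}\big\|_\infty\le C\int|\xi|\,|\hat\zeta(\xi)|\,d\xi .
\]
Expand $\chi$ in its Fourier series and use $\Lambda_1\chi=-\Psi'$. This gives the $L^\infty$-bound in \eqref{diff}. Outside $(-1,2)^n$, the kernel representation of $\Lambda$ gives
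\[
|\Lambda(f^\eps-f)(x)|\le C\|f^\eps-f\|_1(1+|x|)^{-n-1}.
\]
Since $\|f^\eps-f\|_1=O(\eps)$, the $L^1$-bound follows as well. Adding \eqref{drift} and \eqref{diff}, we see that $\Lambda f^\eps+b^\eps\cdot\nabla f^\eps\to g$ in the norm $\|\cdot\|_*$.

Finally, periodic averaging, the oddness of $\chi'$ and \eqref{four} give
\[
\lim_{\eps\to0}\int_{G^\eps}|\partial_2f^\eps|
=\int_G\int_{-1/4}^{1/4}\big|\partial_2f(x)+\zeta(x)\chi'(y)\big|\,dy\,dx\ge4\|\zeta\|_1\ge3\cdot2^k .
\]
Here we used $|r+s|+|r-s|\ge2|s|$. For small $\eps$, the triple $(f^\eps,\psi^\eps,G^\eps)$ has all the properties required at step $k+1$. For odd $k$, exchange $x_1$ and $x_2$ and change the sign of the increment of $\psi$.
\end{proof}

\section{Proofs of the main results}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $g\in C_c^\infty(\R^n\times\R)$ and let $u$ be the solution of (P). Then $u_\nu=e^{-\nu t}u$ solves \eqref{damp} with $k=g_\nu:=e^{-\nu t}g$ and $F=0$. By \eqref{trace}, for every $\lambda\ge0$,
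\[
\|D^{\frac12}u_\nu(\lambda)\|_2^2\le2\|D^{\frac34}u_\nu\|_2\|D^{\frac14}\nabla u_\nu\|_2 .
\]
Propositions \ref{key} and \ref{rellich} now give \eqref{rel} for $u_\nu$ and $g_\nu$, with a constant independent of $\nu$. Let $\nu\to0$ and apply Fatou's lemma, using the Gagliardo integral for the half derivative. This gives \eqref{rel}.

The norms $\|D^{-\frac14}g_\nu\|_2$ stay bounded as $\nu\to0$, because $|\tau|^{-\frac12}$ is locally integrable. Lemma \ref{energy} and Fatou's lemma show that $\nabla u$ and $D^{\frac12}u$ belong to $L^2(\Omega\times\R)$. Hence Theorem \ref{AEN} applies, and $(N)_2$ follows from \eqref{rel}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Translate $f_k$, $\psi_k$ and $g_k$ from Proposition \ref{shear} by $2ke_1$, keeping their names. Put $\psi=\sum_k\psi_k$, $b=\nabla^\perp\psi$ and $A=A_b$. The translated cubes are disjoint. Hence $\psi$ is smooth, $|\nabla\psi|\le K$ and $b\cdot\nabla f_k=b_k\cdot\nabla f_k$. By Lemma \ref{null}, $U_k=e^{-\lambda\Lambda}f_k$ solves the Neumann problem with datum $g_k$, and $\|g_k\|_p\le K$ for all $p$.

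Since $U_k$ is smooth up to the boundary, $\NT(\nabla U_k)\ge|\nabla f_k|$ pointwise. As $f_k$ is supported in a cube of measure one, $\|\NT(\nabla U_k)\|_p\ge\|\nabla f_k\|_1\ge2^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $0<\delta\le1$ and $T\ge1$ put
\[
\mathcal I(u)=\frac1{T\delta}\int_0^T\int_\delta^{2\delta}\int_Q|\nabla u|\,dx\,d\lambda\,dt .
\]
Let $\Sigma=(-1,2)^n\times(-1,T+1)$. Fubini's theorem gives $T\,\mathcal I(u)\le\int_\Sigma\NT(\nabla u)$. Since $|\Sigma|\le3^{n+1}T$, H\"older's inequality yields
\begin{equation}\label{fub}
\mathcal I(u)\le3^{n+1}\,T^{-\frac1p}\,\|\NT(\nabla u)\|_p .
\end{equation}

Fix $k\ge1$. Take $f_k,b_k,g_k$ from Proposition \ref{shear} and let $U=e^{-\lambda\Lambda}f_k$. Since $\|\nabla f_k\|_1\ge2^k$, we can choose $\delta=\delta_k$ so that $\mathcal I(U)\ge\frac78\,2^k$. This value does not depend on $T$.

Let $\bar u$ solve (P) for the matrix $A_{b_k}$ and the datum $1_{(0,T)}(t)g_k(x)$. By Lemma \ref{null}, $\bar u-U$ solves the homogeneous problem on $(0,T)$ with initial value $-U$. The energy identity gives $\int_0^T\|\nabla(\bar u-U)\|_\Hi^2\,dt\le\|U\|_\Hi^2$. Hence
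\[
\mathcal I(\bar u-U)\le(T\delta)^{-\frac12}\|U\|_\Hi .
\]
Choose $T=T_k$ so large that $\mathcal I(\bar u)\ge\frac34\,2^k$. The functional $\mathcal I$ is weakly lower semicontinuous on $L^2(0,T;\V)$. Lemma \ref{hom} therefore provides a real symmetric matrix $B^{(k)}=B_\eps$ whose solution $u_k$, for the same datum, satisfies
\begin{equation}\label{big}
\mathcal I(u_k)\ge2^{k-1} .
\end{equation}
The ellipticity constants of $B^{(k)}$ do not depend on $k$.

It remains to assemble these matrices. Let $\theta_k\in C_c^\infty(-1,T_k+1)$ satisfy $0\le\theta_k\le1$ and $\theta_k=1$ on $[0,T_k]$. Put $R_k=\theta_k(t)(B^{(k)}-\Id)$ and
\[
A(x,t)=\Id+\sum_{k\ge1}R_k\Big(\frac x{r_k},\frac{t-2^{-k}}{r_k^2}\Big).
\]
We require $r_k^2(T_k+1)\le2^{-k-2}$, so that the terms have disjoint supports in time. Then $A$ satisfies [H1]--[H3] and is smooth outside $\{t=0\}$.

Each $R_k$ is a smooth, compactly supported function of $t$ with values in $L^\infty(\R^n)$. The rescaling multiplies its $L^2$-norm by $r_k$ and its $\dot H^\alpha$-seminorm by $r_k^{1-2\alpha}$. We may therefore also require that the $k$-th term has norm at most $2^{-k}$ in $H^{\alpha_k}(\R;L^\infty)$, where $\alpha_k=\frac12-\frac1{k+2}$. For fixed $\alpha<\frac12$ and $\alpha_k\ge\alpha$, the embedding $H^{\alpha_k}\subset H^\alpha$ has norm bounded independently of $k$. Thus $A-\Id\in H^\alpha(\R;L^\infty)$ for every $\alpha<\frac12$.

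Suppose that $A$ satisfies $(N)_p$ with constant $C$. Then so does the matrix $A(r_kx,2^{-k}+r_k^2t)$, which equals $B^{(k)}$ for $0\le t\le T_k$. By causality, its solution for the datum $1_{(0,T_k)}g_k$ coincides with $u_k$ up to time $T_k$. This datum has $L^p$-norm at most $KT_k^{1/p}$. Now \eqref{fub} and \eqref{big} give $2^{k-1}\le3^{n+1}CK$ for all $k$, which is absurd.
\end{proof}

\section{Applications}\label{s6}

\noindent{\it -- Domains above a Lipschitz graph.}
Let $\varphi:\R^n\to\R$ be Lipschitz, and consider the Neumann problem on $\{\lambda>\varphi(x)\}\times\R$. The change of variables $(x,\lambda)\mapsto(x,\lambda+\varphi(x))$ reduces it to (P) for the matrix $PAP^T$, where
\[
P=\begin{pmatrix}\Id&0\\-\nabla\varphi^T&1\end{pmatrix}.
\]
The datum is multiplied by $(1+|\nabla\varphi|^2)^{\frac12}$. Since $P$ is bounded, boundedly invertible and independent of $t$, the hypotheses of Corollary \ref{cor} are preserved. So $(N)_2$ holds on such domains, for any Lipschitz constant.

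\medskip
\noindent{\it -- Media which change in time.}
Let $A_1(x)$ and $A_2(x)$ be measurable, Hermitian and elliptic. Let $c:\R\to[0,1]$ be piecewise in $\dot H^{\frac12}$. Corollary \ref{cor} applies to
\[
A(x,t)=c(t)A_1(x)+(1-c(t))A_2(x).
\]
One may take a step function. One may also take $c(t)=\sin^2(\log\log\frac1{|t|})$ near $t=0$, extended smoothly with compact support. In the second case $A$ oscillates infinitely often between $A_1$ and $A_2$, however far apart they are.

Theorem \ref{thm1} also covers H\"older continuous coefficients. If $|A(x,t)-A(x,s)|\le C|t-s|^\beta$ with $\beta>\frac14$, then $\Theta(A,I)\le C'|I|^{2\beta}$. Hence \eqref{hyp} holds if, in addition, $A$ is independent of $t$ near $-\infty$ and near $+\infty$.

\medskip
\noindent{\it -- Elliptic coefficients with a Carleson condition.}
Consider real elliptic matrices on $\Omega$ for which $\lambda|\nabla A|$ is bounded and $\lambda|\nabla A|^2\,dx\,d\lambda$ is a Carleson measure. The elliptic Neumann problem is solvable in $L^p$ when the Carleson norm is small \cite{DPR}. In the plane it is solvable for some $p>1$ whatever the norm \cite{DHP}. The latter result does not extend to $n\ge2$.

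Indeed, let $\psi$ be the Lipschitz function in the proof of Proposition \ref{prop3}. Take $\vartheta\in C_c^\infty(\R^n)$ with integral one, and put $\Phi(x,\lambda)=\int\psi(x-\lambda z)\vartheta(z)\,dz$. Then $\nabla\Phi$ is bounded. The entries of $\lambda\nabla^2\Phi$ are sums of functions $h_\lambda*\partial_i\psi$, where $h_\lambda=\lambda^{-n}h(\cdot/\lambda)$ and $h\in C_c^\infty(\R^n)$ has integral zero. Since $\nabla\psi$ is bounded, the classical Carleson estimate for such convolutions shows that $A^\Phi$ belongs to the class above. By Lemma \ref{null}, the functions $U_k$ solve the Neumann problem for $A^\Phi$ with the same data $g_k$. So this problem is solvable in no $L^p$.

\begin{thebibliography}{99}

\bibitem{AO} M. Achache and E. M. Ouhabaz, Lions' maximal regularity problem with $H^{\frac12}$-regularity in time, J. Differential Equations 266 (2019).

\bibitem{AkO} G. Akagi and T. Oka, Space-time homogenization for nonlinear diffusion, J. Differential Equations 358 (2023).

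\bibitem{AE} P. Auscher and M. Egert, On non-autonomous maximal regularity for elliptic operators in divergence form, Arch. Math. 107 (2016).

\bibitem{AEN1} P. Auscher, M. Egert and K. Nystr\"om, The Dirichlet problem for second order parabolic operators in divergence form, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{AEN2} P. Auscher, M. Egert and K. Nystr\"om, $L^2$ well-posedness of boundary value problems for parabolic systems with measurable coefficients, J. Eur. Math. Soc. 22 (2020).

\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou, \emph{Asymptotic Analysis for Periodic Structures}, North-Holland, 1978.

\bibitem{Br} R. M. Brown, The method of layer potentials for the heat equation in Lipschitz cylinders, Amer. J. Math. 111 (1989).

\bibitem{CFM} S. Conti, D. Faraco and F. Maggi, A new approach to counterexamples to $L^1$ estimates, Arch. Ration. Mech. Anal. 175 (2005).

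\bibitem{DZ} D. Dier and R. Zacher, Non-autonomous maximal regularity in Hilbert spaces, J. Evol. Equ. 17 (2017).

\bibitem{DHP} M. Dindo\v{s}, S. Hofmann and J. Pipher, Regularity and Neumann problems for operators with real coefficients satisfying Carleson conditions, J. Funct. Anal. 285 (2023).

\bibitem{DLP} M. Dindo\v{s}, L. Li and J. Pipher, The $L^p$ Neumann problem for parabolic operators with coefficients satisfying small Carleson condition, arXiv:2606.09614.

\bibitem{DPR} M. Dindo\v{s}, J. Pipher and D. Rule, Boundary value problems for second-order elliptic operators satisfying a Carleson condition, Comm. Pure Appl. Math. 70 (2017).

\bibitem{DPU} M. Dindo\v{s}, J. Pipher and M. Ulmer, The $L^p$ regularity problem for parabolic operators with transversally independent coefficients, preprint, 2025.

\bibitem{HKMP1} S. Hofmann, C. Kenig, S. Mayboroda and J. Pipher, Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators, J. Amer. Math. Soc. 28 (2015).

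\bibitem{HKMP2} S. Hofmann, C. Kenig, S. Mayboroda and J. Pipher, The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients, Math. Ann. 361 (2015).

\bibitem{JK} D. Jerison and C. Kenig, The Neumann problem on Lipschitz domains, Bull. Amer. Math. Soc. 4 (1981).

\bibitem{Ka} S. Kaplan, Abstract boundary value problems for linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem{KP} C. Kenig and J. Pipher, The Neumann problem for elliptic equations with non-smooth coefficients, Invent. Math. 113 (1993).

\bibitem{KR} C. Kenig and D. Rule, The regularity and Neumann problem for non-symmetric elliptic operators, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{Li} J.-L. Lions, \emph{\'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites}, Springer, 1961.

\bibitem{Ny} K. Nystr\"om, $L^2$ solvability of boundary value problems for divergence form parabolic equations with complex coefficients, J. Differential Equations 262 (2017).

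\bibitem{Sa} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, J. Funct. Anal. 152 (1998).

\end{thebibliography}

\end{document}
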